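\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\ind}{\mathbf{1}}

\begin{document}
\title[A CLT for the empirical Wasserstein distance]{A central limit theorem for the empirical Wasserstein distance in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W_n$ be the quadratic Wasserstein distance between the uniform measure on the $d$-dimensional torus or cube and the empirical measure of $n$ independent samples from it. For every $d\geq5$ we prove that the variance of $W_n^2$ is asymptotic to a positive multiple of $n^{-1-4/d}$, and that $W_n^2$ and $W_n$ satisfy central limit theorems. The limiting variance is the same for the two domains. The proof applies the martingale central limit theorem to the effect of resampling one point, and rests on moment bounds for the Kantorovich potential at the scale of the distance between neighbouring points.
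\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Background and motivation}
The optimal matching problem asks how cheaply a measure can be transported onto a random sample drawn from it. Let $\Omega$ be the flat torus $\R^d/\Z^d$ or the cube $[0,1]^d$, let $m$ be Lebesgue measure on $\Omega$, and let $m_n$ be the empirical measure of $n$ independent points with law $m$. We study
\[
W_n^2:=\min_\pi\int_{\Omega\times\Omega}\dist(x,y)^2\,d\pi(x,y),
\]
where $\pi$ ranges over the couplings of $m$ and $m_n$. There are several reasons to be interested in its distribution.
\begin{enumerate}
\item \underline{Statistics}\\
The distance $W_n$ is a natural goodness-of-fit statistic. For $d=1$ its limit law is known \cite{bgu05}. In higher dimensions the lack of such a law means that critical values are found by simulation \cite{hms21}. The general central limit theorem (CLT) of del Barrio and Loubes \cite{bl19} applies at scale $n^{-1/2}$, and its limit is degenerate when the sample is compared with its own law.
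\item \underline{Random optimisation}\\
A CLT for a Euclidean optimisation problem is usually proved by showing that each point has only a local effect, as for the minimal spanning tree \cite{kl96}. In optimal transport the mass released by removing a point must be carried to wherever that point is reinserted, however far away.
\item \underline{The limits of linearisation}\\
Many precise results on matching come from replacing the Monge--Amp\`ere equation by the Poisson equation \cite{clps14,ast19,gho21}. This is accurate on scales much larger than the spacing $n^{-1/d}$ of the points. It is of interest to know what happens when those scales do not dominate.
\end{enumerate}

The mean of $W_n^2$ has order $n^{-1}\log n$ for $d=2$ and $n^{-2/d}$ for $d\geq3$; see \cite{akt84,tal94,led19,gt21}. Two questions come next.
\begin{question}\label{q:var}
What is the order of the variance of $W_n^2$?
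\end{question}
\begin{question}\label{q:law}
What is the limit law of $W_n^2$ after centring and scaling?
\end{question}
Linearisation suggests a variance of order $n^{-2}\sum_k|k|^{-4}$, where the sum is over $k\in\Z^d$ with $0<|k|\lesssim n^{1/d}$. For $d\leq4$ this sum is carried by wavelengths much larger than the spacing. Fluctuations on the torus in dimensions two, three and four are the subject of recent work of Feng and Mordant \cite{fm26}. For $d\geq5$ the sum is carried by the shortest wavelengths, where the linear theory is not valid. The Poincar\'e inequality gives $\Var[W_n^2]=O(n^{-1-2/d})$, but to our knowledge both questions were open for every $d\geq5$. We answer them here.

\subsection{Statement of main results}
Throughout the paper $d\geq5$, and $\mathcal N$ denotes a standard normal variable.

\begin{theorem}\label{t:clt}
There exists $\sigma=\sigma(d)\geq0$ such that, for both the torus and the cube, as $n\to\infty$
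\[
n^{1+4/d}\,\Var[W_n^2]\to\sigma^2\qquad\text{and}\qquad n^{1/2+2/d}\big(W_n^2-\E[W_n^2]\big)\xrightarrow{d}\sigma\mathcal N.
\]
All moments converge in the second limit.
\end{theorem}

Formula \eqref{e:sigma} expresses $\sigma$ through the optimal transport from Lebesgue measure to a Poisson process on $\R^d$. The limit is never degenerate:

\begin{theorem}\label{t:pos}
For every $d\geq5$ we have $\sigma(d)>0$.
\end{theorem}

The distance itself then has Gaussian fluctuations too.

\begin{corollary}\label{c:W}
The limit $\kappa:=\lim_n n^{2/d}\E[W_n^2]$ exists, is positive and is the same for both domains. Moreover
\[
n^{1/2+1/d}\big(W_n-\E[W_n]\big)\xrightarrow{d}\frac{\sigma}{2\sqrt\kappa}\,\mathcal N.
\]
\end{corollary}

For the cube the existence of $\kappa$ is already known; see \cite{gt21} and the references there. The main estimate behind our results may be useful elsewhere. Write the optimal map from $m$ to $m_n$ as $x\mapsto x+\nabla\phi_n(x)$, with $\int\phi_n\,dm=0$.

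\begin{theorem}\label{t:moments}
For each $p\in[1,\infty)$ there exists $C=C(d,p)$ such that for all $n$
\[
\E\int|\phi_n|^p\,dm\leq Cn^{-2p/d}\qquad\text{and}\qquad\E\int|\nabla\phi_n|^p\,dm\leq Cn^{-p/d}.
\]
\end{theorem}

The first bound improves by a factor $n^{-p/d}$ on what the second gives through the Poincar\'e inequality.

\subsection{Outline of the proof}
We rescale so that the points have density one.

\medskip\underline{Resampling CLT:} We follow the scheme that McAuley \cite{mca24} used for the unbounded excursion component of a Gaussian field, which builds on \cite{kl96,pen01}. The independent inputs are revealed one at a time. Each martingale increment is the conditional expectation of the change caused by resampling one input. If these changes have bounded moments and stabilise, then spatial averaging makes the quadratic variation deterministic, and a CLT follows even though the range of dependence is infinite. Since our sample size is fixed, we reveal the points in the order of their labels instead of lexicographically.

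\medskip\underline{Bounded moments:} By duality, the effect of resampling a point is controlled by the potential $\psi$. A second-order expansion of the mass balance shows that $\psi$ is the solution of the Poisson equation plus a singular integral of a term quadratic in the displacement $\nabla\psi$. The solution of the Poisson equation has bounded moments precisely when $d\geq5$. In the other direction, we test the duality inequality against a power of $\psi$ and bound $|\nabla\psi|^2$ by a power of $\psi$ smaller than one. Together the two inequalities give Theorem~\ref{t:moments}.

\medskip\underline{Stabilisation:} In \cite{mca24} the effect of resampling on distant cubes is summable. Here one expects it to decay like a Coulomb field, so we argue differently. The moment bounds and duality show that the optimal map is approximately a local function of the points. The gradient of a martingale increment, as a function of the position of the new point, is the conditional mean of the flux into the points not yet revealed. This identifies the increment on bounded scales. On large scales exchangeability lets us replace that flux by a multiple of the total flux, which the mass balance controls.

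\medskip\underline{Positivity of variance:} If $\sigma$ vanished, every point of the Poisson process would be the barycentre of the region sent to it. Two nearby points would then have very elongated regions, and this would happen too often to be consistent with Theorem~\ref{t:moments}.

\subsection{Discussion}\leavevmode

\medskip\underline{Related work:} Bounding resampling differences by Kantorovich potentials is an idea from \cite{bl19}. Expansions of the mass balance with a quadratic error underlie \cite{ast19,gho21}, and the regularity theory of \cite{gho21} also gives control of the displacement. Testing against powers of the solution is Moser's device from elliptic theory. The stationary transport from Lebesgue measure to a Poisson process was constructed, and shown to be unique, by Huesmann and Sturm \cite{hs13}. We give a short direct proof of the uniqueness statement we need, which is possible because our potentials are stationary. Concentration bounds for random Euclidean problems are proved in \cite{dmt26}. Su \cite{su26} has recently proved CLTs for the planar travelling salesman and non-bipartite matching problems by a boundary comparison method.

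\medskip\underline{What is not covered:} We treat the quadratic cost and the uniform law only. The centring is by the exact mean, and we obtain no rate of convergence. Lemma~\ref{l:CZ} uses the fact that one marginal is Lebesgue measure, so our argument leaves the following open.
\begin{question}
Does Theorem~\ref{t:clt} hold for the distance between two independent samples?
\end{question}

\section{A CLT for symmetric functionals of uniform points}\label{s:general}
Until Section~\ref{s:cube} we work on the torus. Let $L=n^{1/d}$ and $\T=\R^d/L\Z^d$, and let $X_1,\dots,X_n$ be independent and uniform on $\T$. Functions and measures on $\T$ are identified with periodic ones on $\R^d$. A compactly supported function on $\R^d$ is regarded as a function on $\T$ by periodisation. We write
\[
\langle f\rangle:=\frac1{|\T|}\int_\T f(x)\,dx\qquad\text{and}\qquad\|f\|_p:=\E[\langle|f|^p\rangle]^{1/p}.
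\]
For a stationary field $f$ this is the $L^p$ norm of the random variable $f(0)$, and we use the same symbol for norms of random variables. The shift which moves $x$ to the origin is denoted $\tau_x$. Constants $C$ and $c$ never depend on $n$.

Let $\mu=\sum_j\delta_{X_j}$ and $\cF_k=\sigma(X_1,\dots,X_k)$. Given $t\in(0,1)$ we put $k=\lfloor tn\rfloor$ and
\[
\mu'=\sum_{j\leq k}\delta_{X_j},\qquad\mu''=\sum_{j>k}\delta_{X_j}.
\]
As $n\to\infty$, the pair $(\mu',\mu'')$ converges in law, in the vague topology, to a pair $(\xi',\xi'')$ of independent Poisson processes with intensities $t$ and $1-t$. We write $\xi=\xi'+\xi''$. A \emph{local function} of one or two point configurations is a bounded continuous function of finitely many integrals of functions in $C_c(\R^d)$ against them. Local functions are dense in $L^2$ of the law of $(\xi',\xi'')$.

For each $n$ let $\cC=\cC(X_1,\dots,X_n)$ be bounded, symmetric and invariant under a common translation of the points. Define the stationary fields
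\begin{equation}\label{e:D}
D(x):=\cC(X_1,\dots,X_{n-1},x)-\big\langle\cC(X_1,\dots,X_{n-1},\cdot)\big\rangle,\qquad g_k(x):=\E[D(x)\,|\,\cF_k],
\end{equation}
for $0\leq k<n$. Note that $\langle g_k\rangle=0$.

\begin{theorem}\label{t:gen}
Suppose that the following hold.
\begin{enumerate}
\item (Bounded moments) $\sup_n\|D\|_p<\infty$ for every $p<\infty$.
\item (Stabilisation) For each $t\in(0,1)$ and $\epsilon\in(0,1)$ there is a local function $F$ such that, with $k=\lfloor tn\rfloor$,
\[
\limsup_{n\to\infty}\big\|g_k(0)-\E[F(\mu',\mu'')\,|\,\cF_k]\big\|_2\leq\epsilon.
\]
\end{enumerate}
Then $\gamma(t):=\lim_n\|g_{\lfloor tn\rfloor}\|_2^2$ exists for each $t\in(0,1)$, and any $F$ as in (2) satisfies
\begin{equation}\label{e:gammaF}
\Big|\sqrt{\gamma(t)}-\big\|\E[F(\xi',\xi'')\,|\,\xi']\big\|_2\Big|\leq\epsilon.
\end{equation}
Moreover $n^{-1/2}(\cC-\E[\cC])$ converges in law, with all moments, to a centred normal variable of variance $\int_0^1\gamma(t)\,dt$.
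\end{theorem}

\begin{proof}
By symmetry, $\E[\cC|\cF_{k+1}]-\E[\cC|\cF_k]=g_k(X_{k+1})$. This increment has conditional variance $\langle g_k^2\rangle$ given $\cF_k$, and its $L^p$ norm is $\|g_k\|_p\leq\|D\|_p$. So condition (1) gives Lyapunov's condition. With Burkholder's inequality it also gives $\|\cC-\E[\cC]\|_p\leq C_p\sqrt n$. By the martingale CLT \cite[Chapter~3]{hh80} it remains to prove that
\[
\frac1n\sum_{k=0}^{n-1}\langle g_k^2\rangle=\int_0^1\langle g_{\lfloor tn\rfloor}^2\rangle\,dt\to\int_0^1\gamma(t)\,dt\qquad\text{in }L^1.
\]
By dominated convergence it is enough to treat each fixed $t$.

Take $\epsilon$ and $F$ as in (2), and put $\tilde g(x)=\E[F(\tau_x\mu',\tau_x\mu'')|\cF_k]$. This field is bounded, and it depends only on the points of $\mu'$ within a fixed distance of $x$. Moving one point therefore changes $\langle\tilde g^2\rangle$ by at most $C_F/n$. The Efron--Stein inequality gives $\Var[\langle\tilde g^2\rangle]\to0$. If $\mu'''$ is a copy of $\mu''$ that is conditionally independent of it given $\cF_k$, then
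\[
\E[\langle\tilde g^2\rangle]=\E[F(\mu',\mu'')F(\mu',\mu''')]\to a_\epsilon:=\big\|\E[F(\xi',\xi'')\,|\,\xi']\big\|_2^2.
\]
By stationarity $\limsup_n\|g_k-\tilde g\|_2\leq\epsilon$. Hence
\[
\limsup_n\big|\|g_k\|_2-\sqrt{a_\epsilon}\big|\leq\epsilon\qquad\text{and}\qquad\limsup_n\E\big|\langle g_k^2\rangle-a_\epsilon\big|\leq C\epsilon,
\]
with $C$ independent of $\epsilon$. As $\epsilon$ is arbitrary, $\gamma(t)$ exists, \eqref{e:gammaF} holds, and $\langle g_k^2\rangle\to\gamma(t)$ in $L^1$.
\end{proof}

\section{Stability of the optimal map}\label{s:stability}
From now on $\cC$ is the least cost of transporting Lebesgue measure on $\T$ to $\mu$ with cost function $\frac12\dist^2$. By scaling we may take
\begin{equation}\label{e:scaling}
\cC=\tfrac12n^{1+2/d}\,W_n^2.
\end{equation}
We use Brenier's theorem in its periodic form \cite{ce99}. There is a unique periodic function $\psi$ with $\langle\psi\rangle=0$ such that $\psi+\frac12|\cdot|^2$ is convex and
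\[
Tx:=x+v(x),\qquad v:=\nabla\psi,
\]
pushes Lebesgue measure on $\R^d$ forward to $\mu$. The map $T$ induces the unique optimal coupling on $\T$, and $|v(x)|=\dist(x,Tx)$ almost everywhere. By uniqueness $(\mu,\psi)$ is stationary. The periodic function $\chi(y):=\inf_{x\in\R^d}(\psi(x)+\frac12|x-y|^2)$ satisfies
\begin{equation}\label{e:dual}
\chi(y)\leq\psi(x)+\tfrac12\dist(x,y)^2\quad\text{for all }x,y,\qquad\chi(Tx)=\psi(x)+\tfrac12|v(x)|^2\quad\text{a.e.}
\end{equation}

\subsection{Moment bounds}
Fix a smooth radial probability density $\eta$ supported in the unit ball. Write $\eta_r=r^{-d}\eta(\cdot/r)$ and, for $R\geq1$, $\theta_R=\eta_R*\eta$. Let $G$ be the inverse of $-\Delta$ on $\T$, so that $-\Delta Gf=f-\langle f\rangle$ and $\langle Gf\rangle=0$. The following lemma is the only source of the restriction $d\geq5$.

\begin{lemma}\label{l:green}
With $C$ independent of $R\geq1$,
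\[
\int_\T(G\theta_R)^2\leq CR^{4-d}\qquad\text{and}\qquad\int_\T|\nabla G\theta_R|^2\leq CR^{2-d}.
\]
The fields $u:=\eta*G\mu$ and $\eta*\mu$ are bounded in $\|\cdot\|_p$, uniformly in $n$, for every $p<\infty$.
\end{lemma}

\begin{proof}
The number of non-zero frequencies $\omega\in(2\pi/L)\Z^d$ with $|\omega|\leq\rho$ is at most $Cn\rho^d$. Also $|\hat\theta_R(\omega)|\leq C(1+R|\omega|)^{-d}$. Parseval's identity and a sum over dyadic shells give
\[
\int_\T(G\theta_R)^2=\frac1n\sum_{\omega\neq0}\frac{|\hat\theta_R(\omega)|^2}{|\omega|^4}\leq C\sum_{\rho\in2^\Z}\frac{\rho^{d-4}}{(1+R\rho)^{2d}}\leq CR^{4-d}.
\]
The gradient is treated in the same way. The same sums show that $\int_\T(G\eta)^2$ and $\sup|G\eta|$ are bounded. Now $u(0)=\sum_j(G\eta)(X_j)$ is a sum of independent, centred, bounded terms with bounded total variance, so Rosenthal's inequality bounds its moments. The same applies to $\eta*\mu(0)-1$.
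\end{proof}

We first bound the potential in terms of the displacement.

\begin{lemma}\label{l:CZ}
If $1<q<p<\infty$, then $\|\psi\|_q\leq C\big(1+\||v|^2\|_p\big)$.
\end{lemma}

\begin{proof}
Let $p'<q'$ be the conjugate exponents. Let $f$ be a continuous random function on $\T$ with $\|f\|_{q'}\leq1$, and put $h=\eta*Gf$. Since $T$ pushes Lebesgue measure to $\mu$ and $\langle\psi\rangle=0$,
\[
\int_\T h(Tx)\,dx=\int_\T fu,\qquad\int_\T h=0,\qquad\int_\T\nabla h\cdot v=\int_\T f\,(\eta*\psi).
\]
Therefore
\begin{equation}\label{e:balance}
\int_\T f\,(u-\eta*\psi)=\int_\T\big(h(x+v(x))-h(x)-\nabla h(x)\cdot v(x)\big)\,dx.
\end{equation}
Let $M$ be the Hardy--Littlewood maximal operator. The inequality of Bojarski and Haj\l asz \cite{bh93} states that for smooth $h$ and all $x,y\in\R^d$
\[
|h(y)-h(x)-\nabla h(x)\cdot(y-x)|\leq C|x-y|^2\big(M|\nabla^2h|(x)+M|\nabla^2h|(y)\big).
\]
Put $H=M|\nabla^2Gf|$, so that $M|\nabla^2h|\leq\eta*H$. The Calder\'on--Zygmund and maximal inequalities on $\T$ have constants independent of $L$, by scaling. They give $\|H\|_{q'}\leq C$, and so $\|\eta*H\|_{p'}\leq C$. By the inequalities of Jensen and H\"older and Lemma~\ref{l:green},
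\[
\|(\eta*H)\circ T\|_{p'}^{p'}=\frac1{|\T|}\E\int_\T(\eta*H)^{p'}d\mu\leq\E\big[\langle H^{p'}(\eta*\mu)\rangle\big]\leq C\|H\|_{q'}^{p'}\leq C.
\]
Inserting these bounds in \eqref{e:balance} gives $|\E[\langle f(u-\eta*\psi)\rangle]|\leq C\||v|^2\|_p$. Optimising over $f$, we get $\|u-\eta*\psi\|_q\leq C\||v|^2\|_p$. Finally $\|u\|_q\leq C$, and $\|\psi-\eta*\psi\|_q\leq\|v\|_q\leq1+\||v|^2\|_p$.
\end{proof}

For the converse bound we need a competitor. It is known \cite{led19,gt21} that for $d\geq3$ and $r\geq1$, the expected optimal cost of transporting $m$ to $m_n$ in the cube, with cost function $\dist^r$, is at most $Cn^{-r/d}$. The cost on the torus is no larger. After rescaling, this says that
\begin{equation}\label{e:competitor}
\sup_n\E[\mathcal W_r]<\infty,\qquad\text{where }\mathcal W_r:=\frac1{|\T|}\min_\pi\int\dist(x,y)^r\,d\pi
\end{equation}
and $\pi$ ranges over the couplings of Lebesgue measure on $\T$ and $\mu$.

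\begin{lemma}\label{l:moser}
If $p\geq2$ and $q=p-\frac12$, then $\||v|^2\|_p^p\leq C\big(1+\|\psi\|_q^{p-1}\big)$.
\end{lemma}

\begin{proof}
Let $r=4p-2$ and let $\pi$ attain $\mathcal W_r$. The function $\Gamma(z)=|z|^{p-1}z$ is increasing, so \eqref{e:dual} gives
\[
\int_\T\Gamma\big(\psi+\tfrac12|v|^2\big)\,dx=\int_\T\Gamma(\chi)\,d\mu\leq\int\Gamma\big(\psi(x)+\tfrac12\dist(x,y)^2\big)\,d\pi(x,y).
\]
Subtract $\int_\T\Gamma(\psi)$ from both sides. For $z\in\R$ and $a\geq0$ we have
\[
2^{1-p}a^p\leq\Gamma(z+a)-\Gamma(z)\leq C\big(|z|^{p-1}a+a^p\big).
\]
Since $(p-1)/q+2/r=1$ and $2p\leq r$, H\"older's inequality yields
\[
\langle|v|^{2p}\rangle\leq C\langle|\psi|^q\rangle^{(p-1)/q}\,\mathcal W_r^{2/r}+C\,\mathcal W_r^{2p/r}.
\]
Now take expectations, and use H\"older's inequality again together with \eqref{e:competitor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:moments} (for the torus)]
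Fix $p\geq2$ and put $A=\||v|^2\|_p$, which is finite because $\T$ is bounded. Lemmas~\ref{l:CZ} and~\ref{l:moser} give $A^p\leq C(1+A)^{p-1}$, so $A\leq C$. As $p$ is arbitrary, Lemma~\ref{l:CZ} shows that
\begin{equation}\label{e:moments}
\sup_n\big(\|\psi\|_p+\|v\|_p\big)<\infty\qquad\text{for every }p<\infty.
\end{equation}
This is the theorem, since $\phi_n(x)=L^{-2}\psi(Lx)$.
\end{proof}

The supremum and the Lipschitz constant of a convex function on a ball are bounded in terms of its $L^1$ norm on the doubled ball. So \eqref{e:moments} implies that for each fixed ball $B$ and each $p<\infty$
\begin{equation}\label{e:sup}
\sup_n\E\Big[\sup_B|\psi|^p+\operatorname*{ess\,sup}_B|v|^p\Big]<\infty.
\end{equation}

\subsection{The infinite-volume limit}
Fix $t\in(0,1)$. We call a continuous function $\Phi:\R^d\times\R^d\times\{0,1\}\to\R$ \emph{admissible} if $|\Phi(x,w,i)|\leq C(1+|w|)^2\ind_{|x|\leq|w|+C}$ for some $C$. For such a function we set
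\[
Y_n(\Phi):=\int_{\R^d}\Phi\big(x,v(x),\mu''(\{Tx\})\big)\,dx.
\]
The last argument records whether $x$ is sent to a point that has not yet been revealed.

\begin{lemma}\label{l:limit}
The triples $(\mu',\mu'',\psi)$ are tight, where $\psi$ carries the topology of locally uniform convergence. Any subsequential limit $(\xi',\xi'',\Psi)$ has the following properties.
\begin{enumerate}
\item It is stationary, $\Psi+\frac12|\cdot|^2$ is convex, and $\Psi(0)$ and $\nabla\Psi(0)$ have finite moments of all orders.
\item For admissible $\Phi$, the variables $Y_n(\Phi)$ are bounded in every $L^p$. Along the subsequence, $Y_n(\Phi)$ and $v(0)$ converge in law, jointly with the triple, to the corresponding expressions in $(\xi',\xi'',\Psi)$.
\item The map $x\mapsto x+\nabla\Psi(x)$ pushes Lebesgue measure forward to $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tightness follows from \eqref{e:sup}. By Skorokhod's theorem we may assume that the subsequence converges almost surely. Stationarity and convexity pass to the limit. By convexity, $v$ is locally bounded uniformly in $n$, and $v(x)\to\nabla\Psi(x)$ at each point where the gradients exist. This covers almost every $x$, and by stationarity it covers $x=0$ almost surely. Fatou's lemma completes the proof of (1).

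For almost every $x$, the point $Tx$ is an atom of $\mu'$ or of $\mu''$. If it is an atom of $\mu''$ for infinitely many $n$, then vague convergence makes $x+\nabla\Psi(x)$ an atom of $\xi''$. The same holds for $\mu'$ and $\xi'$. Since $\xi'$ and $\xi''$ have no common atom, $\mu''(\{Tx\})$ is eventually equal to $\xi''(\{x+\nabla\Psi(x)\})$. So the part of $Y_n(\Phi)$ coming from $|x|\leq K$ converges, by bounded convergence. By Minkowski's inequality the remaining part has $L^p$ norm at most
\[
C\int_{|x|>K}\big\|(1+|v(0)|)^2\ind_{|v(0)|\geq|x|-C}\big\|_p\,dx.
\]
By \eqref{e:moments} this is bounded for $K=0$, and it tends to zero as $K\to\infty$, uniformly in $n$. The same bound holds for the limit. This proves (2).

For (3), take $\Phi(x,w,i)=f(x+w)$ with $f\in C_c(\R^d)$, so that $Y_n(\Phi)=\int f\,d\mu$.
\end{proof}

We shall use the mass transport principle in the following form. Let $Q=[0,1)^d$, let $S=\mathrm{id}+\nabla\Psi$, and let $f\geq0$ be a field that is jointly stationary with $\Psi$. Then
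\begin{equation}\label{e:mtp}
\E[f(0)]=\E\int_{S^{-1}(Q)}f(x)\,dx.
\end{equation}
To see this, split $\E\int_Qf$ according to the cube $z+Q$, $z\in\Z^d$, that contains $Sx$, and translate each term by $-z$.

\begin{proposition}\label{p:local}
There is a measurable function $V$ such that $\nabla\Psi(0)=V(\xi)$ almost surely, for every limit in Lemma~\ref{l:limit}. Consequently $\|v\|_2^2\to\E[|V(\xi)|^2]$. Moreover, for each admissible $\Phi$ there is a measurable function $Y(\Phi)$ of $(\xi',\xi'')$ such that, along the full sequence,
\[
(\mu',\mu'',Y_n(\Phi))\xrightarrow{d}(\xi',\xi'',Y(\Phi)).
\]
For every local function $F$ we have
\begin{equation}\label{e:local}
\|Y_n(\Phi)-F(\mu',\mu'')\|_2\to\|Y(\Phi)-F(\xi',\xi'')\|_2,
\end{equation}
and the right side can be made arbitrarily small by the choice of $F$.
\end{proposition}

\begin{proof}
Take two limit laws of $(\mu,\psi)$, possibly equal. Realise them as $(\xi,\Psi)$ and $(\xi,\widetilde\Psi)$, with $\Psi$ and $\widetilde\Psi$ conditionally independent given $\xi$. The triple $(\xi,\Psi,\widetilde\Psi)$ is stationary. Write
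\[
S=\mathrm{id}+\nabla\Psi,\qquad\widetilde S=\mathrm{id}+\nabla\widetilde\Psi,\qquad\chi_\infty(y)=\inf_x\big(\Psi(x)+\tfrac12|x-y|^2\big).
\]
By convexity $\chi_\infty(S0)=\Psi(0)+\frac12|\nabla\Psi(0)|^2$, which is integrable. Both maps push Lebesgue measure to $\xi$. Applying \eqref{e:mtp} to the positive and negative parts of $\chi_\infty\circ\widetilde S$ and $\chi_\infty\circ S$ gives
\[
\E[\chi_\infty(\widetilde S0)]=\E\int_Q\chi_\infty\,d\xi=\E[\chi_\infty(S0)].
\]
The variable $e:=\Psi(0)+\frac12|\nabla\widetilde\Psi(0)|^2-\chi_\infty(\widetilde S0)$ is non-negative by the definition of $\chi_\infty$, and the last display shows that
\[
\E[e]=\tfrac12\E\big[|\nabla\widetilde\Psi(0)|^2\big]-\tfrac12\E\big[|\nabla\Psi(0)|^2\big].
\]
Exchanging $\Psi$ and $\widetilde\Psi$ shows that the right side is also non-positive. So $e=0$ almost surely. This means that $x=0$ minimises $\Psi(x)+\frac12|x-\widetilde S0|^2$, and hence $\nabla\Psi(0)=\nabla\widetilde\Psi(0)$.

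Two conditionally independent variables that agree almost surely are both equal to one function of the conditioning variable. This defines $V$. By stationarity, almost surely $\nabla\Psi(x)=V(\tau_x\xi)$ for almost every $x$. The limits in Lemma~\ref{l:limit}(2) are therefore functions of $(\xi',\xi'')$ that do not depend on the subsequence. The remaining claims follow from uniform integrability and the density of local functions.
\end{proof}

\section{The transport cost}\label{s:cost}
We now verify the two conditions of Theorem~\ref{t:gen} for $\cC$.

\subsection{Resampling a point}

\begin{lemma}\label{l:D}
For every $p<\infty$ we have $\sup_n\|D\|_p<\infty$.
\end{lemma}

\begin{proof}
Let $\cC'$ be the cost after replacing $X_n$ by an independent copy $X_n'$. By Jensen's inequality and symmetry,
\[
\|D\|_p^p\leq\E[|\cC-\cC'|^p]=2\E[(\cC-\cC')_+^p].
\]
By \eqref{e:dual}, the cost of transport to any configuration is at least the integral of $\chi$ against that configuration, with equality for $\mu$. So $\cC-\cC'\leq\chi(X_n)-\chi(X_n')$.

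By exchangeability $\|\chi(X_n)\|_p=\|\psi+\frac12|v|^2\|_p$, which is bounded. The variable $\chi(X_n')$ has the law of $\chi(0)$, whose negative part is at most
\[
\sum_{z\in\Z^d}\Big(\sup_{z+Q}|\psi|-\tfrac12\big(|z|-\sqrt d\big)_+^2\Big)_+.
\]
This sum is bounded in $L^p$, by stationarity and by \eqref{e:sup} with a sufficiently large exponent.
\end{proof}

The points are almost surely distinct, so each atom $y$ of $\mu$ has a \emph{cell} $T^{-1}(y)\subset\R^d$ of volume one. Put
\[
\beta(y):=\int_{T^{-1}(y)}v(x)\,dx,
\]
which is $y$ minus the barycentre of its cell. For a smooth vector field $\zeta$ on $\T$, the flux into the unrevealed points is
\[
J(\zeta):=\int_\T\beta\cdot\zeta\,d\mu''.
\]

\begin{lemma}\label{l:flux}
The field $g_k$ is Lipschitz and $\|\nabla g_k\|_2\leq C$. With $s=1-k/n$,
\begin{equation}\label{e:flux}
\int_\T\nabla g_k\cdot\zeta=\frac1s\,\E[J(\zeta)\,|\,\cF_k].
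\end{equation}
\end{lemma}

\begin{proof}
The cost is a Lipschitz function of each point. If we move $X_j$ by $a$ and keep the cells fixed, the cost of the resulting coupling is at most $\cC+a\cdot\beta(X_j)+\frac12|a|^2$. So the gradient of $\cC$ in $X_j$ equals $\beta(X_j)$ wherever it exists. In particular $\nabla D(X_n)=\beta(X_n)$ almost surely, and
\[
\|\nabla g_k\|_2\leq\|\nabla D\|_2=\|\beta(X_n)\|_2\leq\|v\|_2.
\]
By exchangeability, for each $j>k$,
\[
\E[\beta(X_j)\cdot\zeta(X_j)\,|\,\cF_k]=\E[\langle\nabla D\cdot\zeta\rangle\,|\,\cF_k]=\langle\nabla g_k\cdot\zeta\rangle.
\]
Summing over $j>k$ gives \eqref{e:flux}.
\end{proof}

If $\zeta\in C_c^\infty(\R^d;\R^d)$, then $J(\zeta)=Y_n(\Phi)$ for the admissible function $\Phi(x,w,i)=i\,w\cdot\zeta(x+w)$. We write $J_\infty(\zeta)$ for the limit $Y(\Phi)$ given by Proposition~\ref{p:local}.

\subsection{Large scales}
Identity \eqref{e:flux} only determines $g_k$ up to a slowly varying term. The next lemma shows that this term is negligible.

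\begin{lemma}\label{l:large}
For $t\in(0,1)$ and $k=\lfloor tn\rfloor$, we have $\lim_{R\to\infty}\limsup_{n\to\infty}\|\theta_R*g_k\|_2=0$.
\end{lemma}

\begin{proof}
Let $h=G\theta_R$. Since $\langle g_k\rangle=0$, integration by parts and \eqref{e:flux} give
\[
\theta_R*g_k(0)=\int_\T\nabla g_k\cdot\nabla h=\frac1s\,\E[J(\nabla h)\,|\,\cF_k].
\]
As $s\to1-t>0$, it suffices to show that $J(\nabla h)$ is small in $L^2$. Put $U_j=\beta(X_j)\cdot\nabla h(X_j)$ and $a_j=\ind_{j>k}-s$. Then
\begin{equation}\label{e:split}
J(\nabla h)=\sum_ja_jU_j+s\sum_jU_j.
\end{equation}

The $U_j$ are exchangeable and $\sum_ja_j=0$, so
\[
\E\Big[\Big(\sum_ja_jU_j\Big)^2\Big]=\big(\E[U_1^2]-\E[U_1U_2]\big)\sum_ja_j^2\leq2n\E[U_1^2].
\]
The vector $\beta(X_1)$ depends only on the positions of the other points relative to $X_1$, so it is independent of $X_1$. By Lemma~\ref{l:green}, $n\E[U_1^2]\leq\|v\|_2^2\int_\T|\nabla h|^2\leq CR^{2-d}$. This deals with the first term of \eqref{e:split}.

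For the second term we use Taylor's formula in the form
\[
w\cdot\nabla h(x+w)=h(x+w)-h(x)+\int_0^1\lambda\,\nabla^2h(x+\lambda w):w\otimes w\,d\lambda.
\]
Take $w=v(x)$ and integrate over $\T$. This gives
\begin{equation}\label{e:total}
\sum_jU_j=\int_\T h\,d\mu+\big(\nabla^2G:(\eta_R*Z)\big)(0),
\end{equation}
where $Z$ is the stationary matrix field
\[
Z(z):=\int_{\R^d}\int_0^1\lambda\,\eta\big(x+\lambda v(x)-z\big)\,v(x)\otimes v(x)\,d\lambda\,dx
\]
and $\nabla^2G:A$ means $\sum_{a,b}\partial_a\partial_bGA_{ab}$. The first term on the right of \eqref{e:total} is centred and has variance $\int_\T h^2\leq CR^{4-d}$. The operator $\nabla^2G:$ annihilates constants, and its Fourier multiplier $-\omega\otimes\omega/|\omega|^2$ has Euclidean norm one. By stationarity and Parseval's identity, the second term therefore has $L^2$ norm at most $\|\eta_R*(Z-\E[Z(0)])\|_2$.

Each entry of $Z(0)$ has the form $Y_n(\Phi)$ with $\Phi$ admissible. Given $\epsilon>0$, Proposition~\ref{p:local} provides a matrix-valued local function $F$ such that the field $\widetilde Z(z)=F(\tau_z\mu',\tau_z\mu'')$ satisfies $\limsup_n\|Z-\widetilde Z\|_2\leq\epsilon$. Let $B$ be a centred ball on which $F$ depends. Moving one point from $y$ to $y'$ changes $\eta_R*\widetilde Z(0)$ by at most $C_F(\eta_R*\ind_B(y)+\eta_R*\ind_B(y'))$. For large $n$ the Efron--Stein inequality then gives
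\begin{equation}\label{e:ES}
\Var\big[\eta_R*\widetilde Z(0)\big]\leq C_F\int_{\R^d}(\eta_R*\ind_B)^2\leq C_FR^{-d}.
\end{equation}
Hence
\[
\limsup_n\|\eta_R*(Z-\E[Z(0)])\|_2\leq2\epsilon+C_FR^{-d/2}.
\]
Letting $R\to\infty$ and then $\epsilon\to0$ completes the proof.
\end{proof}

\subsection{The central limit theorem}

\begin{proof}[Proof of Theorem~\ref{t:clt} (for the torus)]
Lemma~\ref{l:D} is condition (1) of Theorem~\ref{t:gen}. For condition (2), fix $t$ and take $0<\delta<1\leq R$. The function $\eta_\delta-\theta_R$ is smooth, radial and compactly supported, with integral zero. So it equals $-\dive\zeta_{\delta,R}$ for some $\zeta_{\delta,R}\in C_c^\infty(\R^d;\R^d)$, namely the gradient of its Newtonian potential. By \eqref{e:flux},
\[
g_k(0)=(g_k-\eta_\delta*g_k)(0)+\frac1s\,\E[J(\zeta_{\delta,R})\,|\,\cF_k]+\theta_R*g_k(0).
\]
The first term has $L^2$ norm at most $\delta\|\nabla g_k\|_2\leq C\delta$. The third is small for large $R$ and $n$, by Lemma~\ref{l:large}. Once $\delta$ and $R$ are fixed, \eqref{e:local} shows that $s^{-1}J(\zeta_{\delta,R})$ is approximated arbitrarily well in $L^2$ by local functions. Conditional expectation is a contraction, so condition (2) holds.

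The result now follows from Theorem~\ref{t:gen} and \eqref{e:scaling}. By \eqref{e:gammaF} the variance is
\begin{equation}\label{e:sigma}
\sigma^2=4\int_0^1\gamma(t)\,dt,\qquad\gamma(t)=\lim_{\delta\to0,\,R\to\infty}\frac{\E\big[\E[J_\infty(\zeta_{\delta,R})\,|\,\xi']^2\big]}{(1-t)^2}.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:W} (for the torus)]
Put $A_n=n^{2/d}W_n^2$ and $\bar A_n=\E[A_n]=\|v\|_2^2$. By Proposition~\ref{p:local}, $\bar A_n\to\kappa:=\E[|V(\xi)|^2]$. This is positive because, almost surely, $V(\xi)$ is an atom of $\xi$ and the origin is not. By Theorem~\ref{t:clt},
\[
\sqrt n\Big(\sqrt{A_n}-\sqrt{\bar A_n}\Big)=\frac{\sqrt n\,(A_n-\bar A_n)}{\sqrt{A_n}+\sqrt{\bar A_n}}
\]
is bounded in $L^2$ and converges in law to $\sigma\mathcal N/(2\sqrt\kappa)$. Its mean therefore tends to zero, and the corollary follows.
\end{proof}

\section{Positivity of limiting variance}\label{s:positivity}
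Let $Sx=x+V(\tau_x\xi)$ be the limiting transport map. It is monotone, and each atom $y$ of $\xi$ has a cell $S^{-1}(y)$ of volume one. Let $\beta(y,\xi)$ be $y$ minus the barycentre of this cell, so that
\[
J_\infty(\zeta)=\sum_{y\in\xi''}\beta(y,\xi)\cdot\zeta(y).
\]
By \eqref{e:mtp}, the sum of $|\beta(y,\xi)|$ over the atoms in any bounded set is integrable.

\begin{lemma}\label{l:bary}
If $\sigma=0$, then almost surely $\beta(y,\xi)=0$ for every atom $y$ of $\xi$.
\end{lemma}

\begin{proof}
If $\sigma=0$, there are values of $t$ arbitrarily close to one with $\gamma(t)=0$. Fix such a $t$, a field $\zeta\in C_c^\infty(\R^d;\R^d)$ and a local function $F$ of one configuration. By \eqref{e:flux},
\[
\E[J(\zeta)F(\mu')]=-s\,\E\Big[F(\mu')\int_\T g_k\dive\zeta\Big].
\]
The right side tends to zero because $\|g_k\|_2\to0$. So Proposition~\ref{p:local} gives $\E[J_\infty(\zeta)F(\xi')]=0$.

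Given $\xi$, the atoms belong to $\xi''$ independently with probability $1-t$. Dividing by $1-t$ and letting $t\to1$, we obtain by dominated convergence
\[
0=\E\sum_{y\in\xi}\beta(y,\xi)\cdot\zeta(y)\,F(\xi-\delta_y)=\E\int_{\R^d}\beta(y,\xi+\delta_y)\cdot\zeta(y)\,F(\xi)\,dy.
\]
The second equality is the Mecke formula \cite[Theorem~4.1]{lp18}. Since $\zeta$ and $F$ are arbitrary, $\beta(y,\xi+\delta_y)=0$ for almost every $(y,\xi)$. A second application of the Mecke formula gives $\E\sum_{y\in\xi}|\beta(y,\xi)|=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pos}]
Suppose that $\sigma=0$. Let $y\neq y'$ be atoms of $\xi$ with $|y-y'|\leq\epsilon$, and let $e$ be the unit vector in the direction of $y'-y$. By monotonicity, $(x'-x)\cdot e\geq0$ for almost all $x\in S^{-1}(y)$ and $x'\in S^{-1}(y')$. Lemma~\ref{l:bary} then gives
\[
\int_{S^{-1}(y')}\int_{S^{-1}(y)}|(x'-x)\cdot e|\,dx\,dx'=(y'-y)\cdot e\leq\epsilon.
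\]
Choose $x'$ for which the inner integral is at most $\epsilon$. By Markov's inequality, at least half of $S^{-1}(y)$ lies in the slab $\{x:|(x'-x)\cdot e|\leq2\epsilon\}$.

This slab meets the ball of radius $\rho$ about $y$ in volume at most $C\epsilon\rho^{d-1}$. That is at most $1/4$ if $\rho=c\epsilon^{-1/(d-1)}$ with $c$ small. So a volume of at least $1/4$ in the cell of $y$ is displaced by more than $\rho$.

For small $\epsilon$, the atoms that have another atom within distance $\epsilon$ have intensity at least $c\epsilon^d$. By \eqref{e:mtp},
\[
\P(|V(\xi)|>\rho)\geq c\epsilon^d=c'\rho^{-d(d-1)}
\]
for all large $\rho$. But $V(\xi)$ has finite moments of all orders by Lemma~\ref{l:limit}, which is a contradiction.
\end{proof}

\section{The cube}\label{s:cube}
We reduce the cube to a torus by reflection, and recover stationarity by placing the mirrors at random.

\begin{proof}[Proof of Theorems~\ref{t:clt} and~\ref{t:moments} and Corollary~\ref{c:W} (for the cube)]
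Now let $\T=\R^d/2L\Z^d$, which has volume $2^dn$. Let $O,X_1,\dots,X_n$ be independent and uniform on $\T$, and include $O$ in every $\cF_k$. Let $\mathcal R$ be the group of order $2^d$ generated by the reflections in the coordinate hyperplanes through $O$. Define $\mu$, $\mu'$ and $\mu''$ as before, with $\delta_{X_j}$ replaced by $\sum_{\varrho\in\mathcal R}\delta_{\varrho X_j}$. The restriction of $\mu$ to $O+[0,L]^d$ is a uniform sample of size $n$. Let $\cC$ be its transport cost in that cube. Then \eqref{e:scaling} holds and $\cC$ is independent of $O$.

Reflecting a coupling in the cube gives a coupling on $\T$. Folding $\T$ onto the cube does not increase distances. So the transport cost on $\T$ is $2^d\cC$. By uniqueness, $\psi$ and $\chi$ are $\mathcal R$-invariant, and $\psi$ restricts to the potential of the cube. Because $O$ is uniform, all our fields are stationary. With probability tending to one no mirror meets a given ball, so $(\mu',\mu'')$ and $(\mu',\mu'',\mu''')$ have the same Poisson limits as before. The earlier proofs apply with the following changes.

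\medskip\underline{Section~\ref{s:general}:} We apply the Efron--Stein inequality conditionally on $O$. Moving one $X_j$ alters $\tilde g$ on at most $2^{d+1}$ balls of fixed radius. By translation invariance, $\E[\langle\tilde g^2\rangle\,|\,O]$ does not depend on $O$.

\medskip\underline{Section~\ref{s:stability}:} Given $O$, the variable $u(0)$ is the sum over $j$ of the independent centred terms $\sum_\varrho(G\eta)(\varrho X_j)$. These obey the same bounds up to a constant, and similarly for $\eta*\mu$. So Lemma~\ref{l:green} holds. The bound \eqref{e:competitor} follows by reflecting an optimal coupling in the cube. The rest of the section uses only these facts, stationarity and the Poisson limit. The uniqueness argument in Proposition~\ref{p:local} also applies to one limit from the torus and one from the cube, so the function $V$ is the same.

\medskip\underline{Lemmas~\ref{l:D} and~\ref{l:flux}:} Moving $X_j$ moves $2^d$ atoms. By symmetry these contribute equally to the cost on $\T$, which is $2^d\cC$. So we still have $\cC-\cC'\leq\chi(X_n)-\chi(X_n')$, and the gradient of $\cC$ in $X_j$ is still $\beta(X_j)$. Replacing $X_j$ by $\varrho X_j$ changes neither its conditional law nor $\mu$. Each of the $2^d(n-k)=s|\T|$ atoms of $\mu''$ therefore contributes $\langle\nabla g_k\cdot\zeta\rangle$ to $\E[J(\zeta)|\cF_k]$, and \eqref{e:flux} is unchanged.

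\medskip\underline{Lemma~\ref{l:large}:} We take $U_j=\sum_\varrho\beta(\varrho X_j)\cdot\nabla h(\varrho X_j)$. These variables are exchangeable, and their $2^d$ summands have a common law. The vector $\beta(X_1)$ is a function of the differences $O-X_1$ and $X_j-X_1$, so it is independent of $X_1$. Hence $n\E[U_1^2]\leq CR^{2-d}$. Given $O$, the variable $\int_\T h\,d\mu$ is centred and has variance at most $C\int_\T h^2$. The bound \eqref{e:ES} holds conditionally on $O$, on the event that no mirror meets the region on which $\eta_R*\widetilde Z(0)$ depends. On that event the conditional mean does not depend on $O$. The complementary event has vanishing probability and $F$ is bounded, so \eqref{e:ES} holds up to a term that tends to zero as $n\to\infty$.

\medskip
The two theorems and the corollary now follow as for the torus. The constant $\kappa$ and the formula \eqref{e:sigma} involve only $V$, so $\kappa$ and $\sigma$ are the same for the two domains.
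\end{proof}

\end{document}
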